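\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sch}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\Isom}{\operatorname{Isom}}

\title[Quasi-isometric rigidity for Anosov flows]{Quasi-isometric rigidity of center-unstable leaves for Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the transitive Anosov flows that have a center-unstable leaf quasi-isometric to a rank one symmetric space of dimension at least three. Up to orbit equivalence such a flow is the suspension of an infranilmanifold automorphism, the geodesic flow of a compact locally symmetric orbifold, or a flow built from an equivariant sphere-filling curve as in the counterexamples of Fenley-Mann-Potrie to Verjovsky's conjecture. The last case requires the stable bundle to be a line. Nothing is assumed about the stable direction. The same conclusion holds whenever a Hamenst\"adt metric is quasisymmetric, on some open set, to a Carnot group of dimension at least two. As a corollary we classify the transitive Anosov flows that are uniformly quasiconformal along an unstable bundle of dimension at least two.
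\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By theorems of Sullivan \cite{Su81}, Tukia \cite{Tu86}, Pansu \cite{Pa89} and Chow \cite{Ch96}, a finitely generated group quasi-isometric to a rank one symmetric space $X$ of dimension at least three is, modulo a finite kernel, a cocompact lattice in $\Isom(X)$. This has a dynamical reading. The center-unstable leaves of the geodesic flow of a closed negatively curved manifold are covered by copies of its universal cover. Hence the coarse geometry of a single leaf decides whether the flow is orbit equivalent to a locally symmetric one.

For a general Anosov flow no group acts cocompactly on a leaf. Butler \cite{Bu25} showed that the geometry survives nonetheless. The universal covers of the center-unstable leaves are Gromov hyperbolic, the Hamenst\"adt metrics \cite{Ham89} on unstable leaves are visual metrics on their boundaries, and orbit equivalences induce quasi-isometries between them. Thus the quasi-isometry type of a leaf is an invariant of the flow, and one would like to know how much of the flow it determines. We answer this question when the leaf has the type of a symmetric space. The answer includes a family of non-algebraic flows that was discovered only recently.

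Throughout, $f^{t}$ is a smooth transitive Anosov flow on a closed connected manifold $M$, with splitting $TM=E^{u}\oplus E^{c}\oplus E^{s}$ and invariant foliations $\W^{*}$, $*\in\{u,s,cu,cs\}$. An orbit equivalence is a homeomorphism carrying oriented orbits to oriented orbits. Symmetric spaces are of noncompact type. The classification has three families of models. In the last two, $X$ is a rank one symmetric space and $\Lambda<\Isom(X)$ is a cocompact lattice.
\begin{enumerate}
\item[(I)] The suspension of a hyperbolic affine automorphism of an infranilmanifold.
\item[(II)] The geodesic flow on $\Lambda\backslash T^{1}X$, where $\Lambda$ acts freely on $T^{1}X$.
\item[(III)] Let $\Lambda$ act on the circle by homeomorphisms so that the diagonal action on $X\times S^{1}$ is free, and let $\xi:S^{1}\to\p X$ be a continuous equivariant surjection. The model is the flow on $\Lambda\backslash(X\times S^{1})$ that keeps $\theta\in S^{1}$ fixed and moves points of $X$ along geodesics away from $\xi(\theta)$.
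\end{enumerate}
Fenley, Mann and Potrie \cite{FMP26} obtained Anosov flows of type (III), up to the direction of time, from Cannon-Thurston maps of closed hyperbolic $3$-manifolds. These flows disproved Verjovsky's conjecture that codimension one Anosov flows in dimension at least four are suspensions.

\begin{thm}\label{thm:qi}
Suppose that the universal cover of one center-unstable leaf of $f^{t}$ is quasi-isometric to a rank one symmetric space $X$ with $\dim X\geq3$. Then $f^{t}$ is orbit equivalent to a flow of type \textup{(I)}, or to a flow of type \textup{(II)} or \textup{(III)} modeled on $X$. Type \textup{(III)} occurs only if $\dim E^{s}=1$.
\end{thm}

In particular, if $\dim E^{s}\geq2$ then the flow is orbit equivalent to an algebraic one. If $\dim E^{s}=1$, the construction of Fenley-Mann-Potrie is the only alternative to a suspension. The hypothesis is necessary for types (II) and (III), whose leaves are covered by $X$. The restriction $\dim X\geq3$ cannot be dropped, since the leaves of every three-dimensional Anosov flow are quasi-isometric to the hyperbolic plane. We do not determine which pairs $(\Lambda,\xi)$ in (III) give Anosov flows.

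We derive Theorem \ref{thm:qi} from a local statement about Hamenst\"adt metrics, whose definition is recalled in Section \ref{sec:ham}. The \emph{Iwasawa group} of $X$ is the nilpotent group identified with $\p X$ minus a point.

\begin{thm}\label{thm:carnot}
Suppose that $\dim E^{u}\geq2$ and that some nonempty open subset of an unstable leaf, with its Hamenst\"adt metric, is quasisymmetrically homeomorphic to an open subset of a Carnot group $N$. Then $f^{t}$ is orbit equivalent to a flow of type \textup{(I)}, \textup{(II)} or \textup{(III)}. In the last two cases $N$ is the Iwasawa group of $X$, and in the last case $\dim E^{s}=1$.
\end{thm}

The flow is \emph{uniformly quasiconformal on $E^{u}$} if $\|Df^{t}|_{E^{u}_{x}}\|\,\|(Df^{t}|_{E^{u}_{x}})^{-1}\|$ is bounded independently of $x$ and $t$.

\begin{cor}\label{cor:qc}
Suppose that $\dim E^{u}\geq2$ and that $f^{t}$ is uniformly quasiconformal on $E^{u}$. Then $f^{t}$ is orbit equivalent to a flow of type \textup{(I)}, or to a flow of type \textup{(II)} or \textup{(III)} modeled on real hyperbolic space. Type \textup{(III)} occurs only if $\dim E^{s}=1$.
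\end{cor}

\begin{rem}\label{rem:lit}
The closest earlier results are the rigidity theorems for quasiconformal Anosov flows of Kanai \cite{Ka93}, Yue \cite{Yu96}, Sadovskaya \cite{Sa05} and Fang \cite{Fa07}, and for holomorphic Anosov systems of Ghys \cite{Gh95}. Their conclusions are smooth where ours are topological. Their hypotheses concern the derivative of the flow along \emph{both} bundles, usually together with an invariant volume or contact form. Ours is one-sided and depends only on the orbit equivalence class.

Several of our tools are borrowed. Section \ref{sec:charts} adapts Tukia's argument \cite{Tu86}, extended to Carnot groups by Dymarz-Fisher-Xie \cite{DFX23}, from groups to the holonomy pseudogroup. Schwarzian derivatives of holonomies appear in \cite{Gh95}, and the end of Section \ref{sec:planar} is modeled on Sullivan's treatment of invariant line fields \cite{Su81}. Proposition \ref{prop:circle} is a variant of Carri\`ere's theorem on Riemannian flows \cite{Ca84}. Lemma \ref{lem:positive} uses the method of Carri\`ere-Ghys \cite{CG85} for proving non-amenability; see also \cite{BG03}.
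\end{rem}

The paper is organized as follows. Section \ref{sec:ham} collects properties of Hamenst\"adt metrics. In Section \ref{sec:charts} we identify all unstable leaves with $N$ so that holonomies become conformal. When $N=\R^{2}$ there is no Liouville theorem, and Section \ref{sec:planar} supplies a substitute; it is not needed for other $N$. Section \ref{sec:develop} constructs a developing map and recognizes the suspensions. In Section \ref{sec:classify} we treat the remaining flows and prove the results above.

\section{Hamenst\"adt Metrics}\label{sec:ham}

\begin{notation}
We put $u=\dim E^{u}$ and $s=\dim E^{s}$, and write $d^{u},d^{s},d^{cs}$ for distances along leaves. The symbols $\ls$ and $\asymp$ denote comparison up to constants that do not depend on the points or times involved. A \emph{holonomy map} is always a holonomy of $\W^{cs}$ between open subsets of unstable leaves. In particular each $f^{t}:\W^{u}(x)\to\W^{u}(f^{t}x)$ is a holonomy map.
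\end{notation}

We use the following standard facts \cite{FH19}. The leaves of $\W^{u}$ and $\W^{s}$ are homeomorphic to Euclidean spaces. By transitivity every leaf of $\W^{cu}$ and of $\W^{cs}$ is dense. Such a leaf is simply connected unless it contains a periodic orbit, in which case that orbit generates its fundamental group.

Fix an adapted Riemannian metric. Thus for some $a>0$ and all $t\geq0$ the map $f^{t}$ expands $E^{u}$ by at least $e^{at}$, contracts $E^{s}$ by at least the same factor, and does not increase lengths in center-stable leaves. The \emph{Hamenst\"adt metric} on an unstable leaf is
\[
\rho(y,z)=\exp\big(-a\sup\{t\in\R: d^{u}(f^{t}y,f^{t}z)\leq1\}\big).
\]
It is a proper doubling metric inducing the leaf topology \cite[Sections 2 and 5]{Bu25}, and
\begin{equation}\label{scaling}
\rho(f^{t}y,f^{t}z)=e^{at}\rho(y,z).
\end{equation}
Its balls $B_{\rho}(x,r)$ are images of Riemannian unit balls under the flow. They are therefore connected and vary continuously with $x$ and $r$. The next lemma is a form of \cite[Lemma 5.1]{Bu25}.

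\begin{lem}\label{lem:holonomy}
Given $R,\e>0$, whenever $x,y\in M$ are sufficiently close there is a holonomy map $h_{x,y}:B_{\rho}(x,R)\to\W^{u}(y)$, along paths of length less than $\e$, which is $(1+\e)$-biLipschitz and satisfies $\rho(h_{x,y}(x),y)<\e$. Moreover every holonomy map is, near each point of its domain, $2$-biLipschitz up to a scale factor.
\end{lem}

\begin{proof}
Flow backward for a fixed time so that the ball lies in a local product neighborhood, apply the local holonomy, and flow forward again. As $d(x,y)\to0$ the connecting paths shrink uniformly. By continuity this gives everything except the biLipschitz bound for pairs with $\rho(z,z')<1$. Flow such a pair forward until its distance is $1$. The connecting paths do not get longer, so the bound holds there, and \eqref{scaling} carries it back.

For the last claim, a path in a center-stable leaf is homotopic in that leaf to a stable path followed by an orbit segment. The stable path becomes arbitrarily short under the flow, so the first claim and \eqref{scaling} apply.
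\end{proof}

An embedding $q$ of metric spaces is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $d(x,y)\leq t\,d(x,z)$ implies $d(qx,qy)\leq\eta(t)\,d(qx,qz)$.

From now on we assume the hypothesis of Theorem \ref{thm:carnot}, so that $\dim N=u\geq2$. Let $1\in N$ be the identity, $\delta_{r}$ the dilations, and $V$ the horizontal layer. An inner product on $V$ defines a Carnot-Carath\'eodory metric $d_{N}$, and different inner products give biLipschitz metrics. Put $|z|=d_{N}(1,z)$. A map $q$ from part of $\W^{u}(x)$ to $N$ is \emph{normalized at $x$} if
\[
q(x)=1,\qquad \max\{|q(z)|:\rho(x,z)\leq1\}=1.
\]
This can be arranged by a left translation and a dilation.

\begin{lem}\label{lem:compact}
Let $x_{n}\to x$ and $R_{n}\to\infty$, and let $q_{n}:B_{\rho}(x_{n},R_{n})\to N$ be $\eta$-quasisymmetric embeddings normalized at $x_{n}$. Then a subsequence of $q_{n}\circ h_{x,x_{n}}$ converges to an $\eta$-quasisymmetric homeomorphism $q:\W^{u}(x)\to N$ normalized at $x$. The maps and their inverses converge locally uniformly.
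\end{lem}

\begin{proof}
By Lemma \ref{lem:holonomy} the maps $h_{x,x_{n}}$ are defined on balls exhausting $\W^{u}(x)$ and have biLipschitz constants tending to $1$. Normalized quasisymmetric families are compact \cite[Chapter 10]{He01}, which gives a limit embedding $q$. It is proper by quasisymmetry and open by invariance of domain, hence onto. For the same reasons the images of the approximating maps exhaust $N$, and their inverses are equicontinuous on compact sets.
\end{proof}

\section{Conformal Charts}\label{sec:charts}

Let $m$ be Haar measure on $N$ and $Q$ the homogeneous dimension. We need the following facts \cite{Pa89}, \cite{HKST01} about an $\eta$-quasisymmetric embedding $h$ of an open subset of $N$ into $N$. It preserves null sets and is Pansu differentiable almost everywhere, with the usual chain rule. Write $dh$ for the restriction of the differential to $V$ and $J_{h}$ for the Jacobian. Then $\|dh\|$ is the minimal $Q$-weak upper gradient of $h$, and for some $K=K(\eta)$,
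\[
\|dh\|\,\|(dh)^{-1}\|\leq K,\qquad \|dh\|^{Q}\leq KJ_{h}.
\]

A locally quasisymmetric homeomorphism is \emph{conformal} if $dh$ is almost everywhere a multiple of an isometry. A \emph{similarity} of $N$ is a composition of a left translation, a dilation, and a graded automorphism that is isometric on $V$. For $N=\R^{2}$ conformal maps are locally holomorphic or antiholomorphic. In the other cases we have the Liouville theorem of Capogna-Cowling \cite{CC06} and Cowling-Ottazzi \cite{CO15}.

\begin{thm}\label{thm:liouville}
Suppose $\dim N\geq3$, and consider the conformal maps between connected open subsets of $N$. Either they are all restrictions of similarities, or $N=\p X\setminus\{\infty\}$ is the Iwasawa group of a rank one symmetric space $X$ and they are exactly the restrictions of boundary maps of isometries of $X$.
\end{thm}

In every case a conformal homeomorphism of $N$ onto itself is a similarity.

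Let $\mathcal P$ be the space of inner products on $V$ modulo scaling. It is a nonpositively curved symmetric space on which $GL(V)$ acts isometrically. A \emph{conformal structure} on an open subset of $N$ is a measurable map to $\mathcal P$. The \emph{standard} one is the constant map given by the chosen inner product.

\begin{lem}\label{lem:limit}
Let $h_{n}$ be uniformly quasisymmetric embeddings of a ball $B\subset N$ that converge uniformly to an embedding $h$. Let $\mu_{n}$ be conformal structures on a bounded open set containing $B$ and all $h_{n}(B)$. If $\mu_{n}$ converges in measure to the standard structure and $h_{n}^{*}\mu_{n}=\mu_{n}$ on $B$, then $h$ is conformal.
\end{lem}

\begin{proof}
After passing to a subsequence there are sets $E_{n}$ with $\sum m(E_{n})<\infty$, off which $\mu_{n}$ is within $o(1)$ of the standard structure. Off $E_{n}\cup h_{n}^{-1}(E_{n})$ we then have $\|dh_{n}\|^{Q}\leq(1+o(1))J_{h_{n}}$. Fix a ball $B'\Subset B$ and put $A_{k}=B'\setminus\bigcup_{n\geq k}E_{n}$. For $n\geq k$,
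\[
\int_{A_{k}}\|dh_{n}\|^{Q}\,dm\leq(1+o(1))\,m(h_{n}(B'))+K\,m(E_{n}).
\]
The functions $\|dh_{n}\|$ are bounded in $L^{Q}(B')$, and any weak limit is a weak upper gradient of $h$. Letting $n\to\infty$ and then $k\to\infty$ gives
\[
\int_{B'}\|dh\|^{Q}\,dm\leq m\big(h(\overline{B'})\big)=\int_{B'}J_{h}\,dm.
\]
Hence $\|dh\|^{Q}\leq J_{h}$ almost everywhere. At such a point the Pansu differential maps the closed unit ball onto a closed subset of full measure in the closed ball of radius $\|dh\|$. It therefore maps onto that ball, and is a similarity.
\end{proof}

\begin{prop}\label{prop:charts}
For a suitable inner product on $V$ and a suitable $\eta$, each unstable leaf $\W^{u}(x)$ carries a nonempty set $\CC_{x}$ of $\eta$-quasisymmetric homeomorphisms onto $N$ with the following properties.
\begin{enumerate}
\item $\CC_{x}$ is one orbit under postcomposition with similarities.
\item Every holonomy map is conformal in these charts.
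\item If $x_{n}\to x$ and $q_{n}\in\CC_{x_{n}}$ is normalized at $x_{n}$, then a subsequence of $q_{n}\circ h_{x,x_{n}}$ converges to an element of $\CC_{x}$ normalized at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q_{0}:U_{0}\to U\subset N$ be the quasisymmetric homeomorphism given by the hypothesis. Transport by $q_{0}$ the holonomy maps between open subsets of $U_{0}$. By Lemma \ref{lem:holonomy} they are locally quasisymmetric with a common distortion function. Countably many of them realize all their germs, since a holonomy is determined by a chain of charts from a finite atlas.

For almost every $z\in U$, the pullbacks to $z$ of the standard structure by all these germs form a bounded subset of $\mathcal P$. Let $\mu(z)$ be its circumcenter. By the chain rule $\mu$ is a conformal structure invariant under all the transported holonomy maps. Choose a point $z_{0}$ at which $\mu$ is approximately continuous, and from now on use an inner product in the class $\mu(z_{0})$.

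Put $x_{0}=q_{0}^{-1}(z_{0})$ and choose $t_{n}\to\infty$ such that $x_{n}=f^{t_{n}}x_{0}$ converges to a point $x_{*}$. Let $A_{n}(z)=\delta_{r_{n}}(z_{0}^{-1}z)$, with $r_{n}$ chosen so that $A_{n}\circ q_{0}\circ f^{-t_{n}}$ is normalized at $x_{n}$. Then $r_{n}\to\infty$, so $\mu_{n}=(A_{n})_{*}\mu$ converges in measure on bounded sets to the standard structure. By \eqref{scaling} and Lemma \ref{lem:compact}, a subsequence of
\[
p_{n}=A_{n}\circ q_{0}\circ f^{-t_{n}}\circ h_{x_{*},x_{n}}
\]
converges to a quasisymmetric homeomorphism $q_{*}:\W^{u}(x_{*})\to N$. Let $h$ be a holonomy map between open subsets of $\W^{u}(x_{*})$. On small balls the maps $p_{n}hp_{n}^{-1}$ are uniformly quasisymmetric, preserve $\mu_{n}$, and converge to $q_{*}hq_{*}^{-1}$. By Lemma \ref{lem:limit} the latter map is conformal.

Every center-stable leaf meets $\W^{u}(x_{*})$. Composing holonomy maps into $\W^{u}(x_{*})$ with $q_{*}$ therefore gives each unstable leaf an atlas with conformal transitions, in which all holonomy maps are conformal. Let $\CC_{x}$ be the set of conformal homeomorphisms $\W^{u}(x)\to N$. Then (2) holds, and (1) holds whenever $\CC_{x}$ is nonempty. For $x$ in the dense leaf $\W^{cu}(x_{*})$, the set $\CC_{x}$ contains a map $q_{*}\circ f^{t}$, which has the same distortion function $\eta$ as $q_{*}$. Limits of conformal maps are conformal by Lemma \ref{lem:limit}. Thus Lemma \ref{lem:compact} shows that every $\CC_{x}$ contains an $\eta$-quasisymmetric map, and it also gives (3).
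\end{proof}

We write $q_{x}$ for an element of $\CC_{x}$ normalized at $x$. It is unique up to isometric similarities fixing $1$. The map $q_{f^{t}x}\circ f^{t}\circ q_{x}^{-1}$ is a similarity fixing $1$, and we denote its ratio by $e^{\tau(x,t)}$. By \eqref{scaling},
\[
e^{-\tau(x,t)}=\max\{|q_{x}(z)|:\rho(x,z)\leq e^{-at}\}.
\]
The function $\tau$ is an additive cocycle over the flow, and it is continuous by (3). It is strictly increasing in $t$ because $|\cdot|$ has no local maxima on $N$. By compactness, $\tau(x,t)\to\pm\infty$ uniformly as $t\to\pm\infty$.

\section{Two-Dimensional Unstable Leaves}\label{sec:planar}

In this section $N=\R^{2}=\mathbb C$. We show that holonomy maps obey the conclusion of the Liouville theorem even though general conformal maps do not.

\begin{prop}\label{prop:mobius}
In the charts $\CC_{x}$, every holonomy map with connected domain is a M\"obius transformation or the complex conjugate of one.
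\end{prop}

The claim is local, and lifts of $f^{t}$ to connected finite covers are transitive. So we may assume that $E^{u}$ is oriented and use only orientation-preserving charts. Each unstable leaf is then a complex affine line, holonomy maps are holomorphic, and the maps $f^{t}$ are affine.

For $p\in\W^{s}(z)$ let $h_{z,p}$ be the holonomy along a path from $z$ to $p$ in $\W^{s}(z)$. Let $\Sch(z,p)$ be its Schwarzian derivative at $z$. This is a quadratic differential at $z$, and we measure its size in the chart $q_{z}$. Every holonomy germ at $z$ has the form $f^{t}\circ h_{z,p}$, so we must prove that $\Sch\equiv0$. We have
\begin{equation}\label{cocycle}
\Sch(z,p')=\Sch(z,p)+h_{z,p}^{*}\Sch(p,p'),\qquad |\Sch(f^{t}z,f^{t}p)|=e^{-2\tau(z,t)}|\Sch(z,p)|.
\end{equation}
By Proposition \ref{prop:charts}(3), $\Sch$ is continuous on pairs at bounded stable distance, up to the rotation ambiguity in $q_{z}$.

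Fix $\delta>0$ much smaller than the scale of the local product structure. If $d^{s}(z,p)\leq\delta$, then in normalized charts $h_{z,p}$ is univalent on a disk of definite radius, with derivative $\asymp1$ at the center. Hence $|\Sch(z,p)|\ls1$ by the Koebe estimates. Let $P$ be the stable ball of radius $\delta/2$ about $z$. For $p,p'\in P$ and $T\geq0$, equation \eqref{cocycle} now gives
\begin{equation}\label{increment}
d^{s}(f^{-T}p,f^{-T}p')\leq\delta\quad\Longrightarrow\quad|\Sch(z,p)-\Sch(z,p')|\ls e^{2\tau(p,-T)}.
\end{equation}
The point is that the right side is an area.

\begin{lem}\label{lem:area}
If $T\geq0$ and $p_{i}\in P$ are points such that the $z_{i}=f^{-T}p_{i}$ are $\delta/3$-separated for $d^{s}$, then $\sum_{i}e^{2\tau(p_{i},-T)}\ls1$.
\end{lem}

\begin{proof}
Let $B$ be a small Hamenst\"adt ball about $z$, of fixed radius. Divide $M$ into finitely many pieces so small that Lemma \ref{lem:holonomy} applies within each piece, with $R=1$ and $\e=\delta/100$. It suffices to treat those $z_{i}$ lying in one piece. Fix a point $x$ of that piece and define holomorphic embeddings
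\[
k_{i}=h_{z_{i},x}\circ f^{-T}\circ h_{z,p_{i}}:B\to\W^{u}(x).
\]
In the chart $q_{x}$ their images lie in a fixed bounded set. By Koebe's theorem $k_{i}(B)$ contains a disk of radius $\asymp e^{\tau(p_{i},-T)}$. So it is enough to show that the images are disjoint.

Suppose $k_{i}(w)=k_{j}(w')$. Then $f^{-T}h_{z,p_{i}}(w)$ and $f^{-T}h_{z,p_{j}}(w')$ are joined by a center-stable path of length at most $\delta/50$, and so are their images under $f^{T}$. The local product structure at $z$ forces $w=w'$. It also shows that the holonomy along the image path is $h_{z,p_{j}}h_{z,p_{i}}^{-1}$. Thus $k_{i}=k_{j}$ near $w$, and hence on all of $B$.

Evaluating at $z$, we find that $z_{i}$ and $z_{j}$ are joined by a center-stable path of length at most $\delta/50$. Its image under $f^{T}$ joins two points of $P$, so it has no net displacement in the flow direction. Therefore $d^{s}(z_{i},z_{j})<\delta/3$ and $i=j$.
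\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mobius}]
Suppose first that $s\geq2$, and let $p$ be an interior point of $P$. Choose $k$ disjoint compact arcs in $P$, each running from within $1/k$ of $z$ to within $1/k$ of $p$. For large $T$ their images under $f^{-T}$ are at mutual stable distance greater than $\delta$. Choose a maximal $\delta/3$-separated subset of each image. By Lemma \ref{lem:area}, on one of the arcs the sum of the corresponding numbers $e^{2\tau(p_{i},-T)}$ is $\ls1/k$. The endpoints of this arc are joined by a chain through distinct points $p_{i}$, each step of which satisfies the hypothesis of \eqref{increment}. So the values of $\Sch(z,\cdot)$ at the endpoints differ by $\ls1/k$. Letting $k\to\infty$ gives $\Sch(z,p)=0$. By \eqref{cocycle} we get $\Sch\equiv0$.

Now suppose that $s=1$. Any partition of the interval $P$ has, for large $T$, a refinement whose steps have length between $\delta/3$ and $\delta$ after applying $f^{-T}$. So \eqref{increment} and Lemma \ref{lem:area} bound the variation of $\Sch(z,\cdot)$ on $P$. By \eqref{cocycle}, its variation on the stable ball of radius $R$ about $z$ is at most a constant $C_{R}$ independent of $z$.

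Call $z$ \emph{collinear} if the values $\Sch(z,p)$, $p\in\W^{s}(z)$, lie on a real line through $0$. The set of collinear points is closed, and it is a union of center-stable leaves by \eqref{cocycle}. We claim it is nonempty, and hence equal to $M$. Write the derivative of $\Sch(z,\cdot)$ as $\theta\,d\nu$, with $\nu$ a positive measure on $\W^{s}(z)$ and $|\theta|=1$. If $\nu=0$ then $z$ is collinear. Otherwise we may move $z$ along its stable leaf and assume that it is a Lebesgue point of $\theta$ for $\nu$. Let $I_{T}$ be the image under $f^{T}$ of the stable ball of radius $R$ about $f^{-T}z$. These intervals shrink to $z$, and
\[
\nu(I_{T})\leq C_{R}\,e^{2\tau(z,-T)},\qquad\int_{I_{T}}|\theta-\theta(z)|\,d\nu=o(\nu(I_{T})).
\]
So on that ball the values of $\Sch(f^{-T}z,\cdot)$ lie within $o(1)$ of a real line through $0$. As $R$ is arbitrary, every limit point of $f^{-T}z$ as $T\to\infty$ is collinear. This proves the claim.

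The Schwarzians of two holonomy maps defined near $z$ are holomorphic and, by the claim, pointwise linearly dependent over $\R$. By the open mapping theorem their germs are linearly dependent over $\R$. Hence the germs at $z$ of all such Schwarzians span a real vector space $\mathcal V_{z}$ of dimension at most one. The chain rule for Schwarzians gives $h^{*}\mathcal V_{h(z)}=\mathcal V_{z}$ for every holonomy map $h$.

Suppose that $\Sch\not\equiv0$. Then on some open subset of an unstable leaf $\mathcal V$ is generated by a differential without zeros. Every center-stable leaf meets this subset. Hence for every $z$ the space $\mathcal V_{z}$ is generated, in the chart $q_{z}$, by some $\Phi(w)\,dw^{2}$ with $\Phi(0)\neq0$. The number $\kappa(z)=|\Phi'(0)/\Phi(0)|$ is well defined and locally bounded, hence bounded on $M$. Invariance under the flow gives $\kappa(z)=e^{\tau(z,t)}\kappa(f^{t}z)$, and letting $t\to-\infty$ shows that $\kappa\equiv0$. So $\mathcal V$ is generated by constant differentials in affine charts. For a holonomy map $h$ it follows that $(h')^{2}$ is locally constant. Thus $h$ is locally affine and $\Sch\equiv0$, a contradiction.
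\end{proof}

\section{The Developing Map}\label{sec:develop}

We return to general $N$ and put $\hat N=N\cup\{\infty\}$. By Theorem \ref{thm:liouville} and Proposition \ref{prop:mobius}, holonomy maps are locally restrictions of elements of a group $G$ acting on $\hat N$, where one of the following holds.
\begin{enumerate}
\item[(a)] $G$ is the group of similarities. We then set $X=G/G_{1}\cong N\times\R$, where $G_{1}$ is the compact group of isometric similarities fixing $1$.
\item[(b)] $G=\Isom(X)$ for a rank one symmetric space $X$ with $\p X=\hat N$.
\end{enumerate}
In both cases there is a point $o\in X$ fixed by the isometric similarities that fix $1$, such that $t\mapsto\delta_{e^{-t}}o$ is a curve from $\infty$ to $1$. We call its $G$-translates \emph{lines}. In case (b) they are the geodesics, and we scale $X$ so that they have unit speed. The lines issuing from a point $g(\infty)$ foliate $X$, and exactly one of them ends at each other point of $\hat N$.

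Let $\wt M$ be the universal cover of $M$ and $\Gamma$ its deck group. We keep the same notation for the lifted flow and foliations. Elements of $G$ are determined by their restrictions to open sets, so the monodromy principle applies to our charts. It gives a homomorphism $\sigma:\Gamma\to G$ and a continuous $\sigma$-equivariant map
\[
D:\wt M\to\hat N
\]
that is constant on center-stable leaves and satisfies $D|_{\W^{u}(x)}=g_{x}\circ q_{x}$ for some $g_{x}\in G$. Define
\[
\xi(x)=g_{x}(\infty),\qquad\pi(x)=g_{x}o.
\]
These maps are equivariant and do not depend on the choice of $q_{x}$. They are continuous by Proposition \ref{prop:charts}(3), since elements of $G$ that converge to the identity locally uniformly on $N$ converge in $G$.

Thus $D$ maps $\W^{u}(x)$ homeomorphically onto $\hat N\setminus\{\xi(x)\}$. In particular $\xi$ is constant on center-unstable leaves. We regard it as a continuous map $\xi:Y\to\hat N$, where $Y$ is the space of center-unstable leaves in $\wt M$. From the definition of $\tau$,
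\begin{equation}\label{line}
\pi(f^{t}x)=g_{x}\delta_{e^{-\tau(x,t)}}o.
\end{equation}
So $\pi$ maps the orbit of $x$ homeomorphically onto the line from $\xi(x)$ to $D(x)$.

\begin{prop}\label{prop:product}
The space $Y$ is a simply connected Hausdorff manifold of dimension $s$.
\begin{enumerate}
\item The map $x\mapsto(\pi(x),\W^{cu}(x))$ is an equivariant homeomorphism $\wt M\to X\times Y$. It takes orbits to the sets $\ell\times\{y\}$, where $\ell$ is a line issuing from $\xi(y)$.
\item For $\zeta\in\hat N$, the components of $D^{-1}(\zeta)$ are center-stable leaves. They correspond bijectively to the components of $Y\setminus\xi^{-1}(\zeta)$, and each of the latter is homeomorphic to $\R^{s}$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{line} there are no closed orbits in $\wt M$, and $\pi$ maps each center-unstable leaf bijectively onto $X$. So the map in (1) is a continuous bijection.

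In a foliation chart for $\W^{cu}$ around $x$, the pair formed by $\pi$ and the transverse coordinate is a continuous injection between manifolds of equal dimension, so it is open. Hence all plaques near that of $x$ meet $\pi^{-1}(\pi(x))$. Since $\pi$ is injective on leaves, these plaques lie in distinct leaves. Thus the transverse coordinate is a chart for $Y$, and our bijection is a local homeomorphism. This proves (1), and the properties of $Y$ follow from those of $\wt M$.

In a small foliation chart for $\W^{cs}$, a fiber of $D$ is at most one plaque. So the components of $D^{-1}(\zeta)$ are leaves. By (1), the space of orbits in $D^{-1}(\zeta)$ is $Y\setminus\xi^{-1}(\zeta)$. A center-stable leaf in $\wt M$ contains no closed orbit, so its space of orbits is homeomorphic to a stable leaf.
\end{proof}

We can now settle the case of constant $\xi$, which includes all of case (a). We use a theorem of Hammerlindl \cite{Ha14}. Suppose that on the universal cover of an Anosov diffeomorphism, the unstable leaf of any point $x_{1}$ meets the stable leaf of any point $x_{2}$ in exactly one point $x_{12}$. Suppose also that $d^{u}(x_{1},x_{12})+d^{s}(x_{2},x_{12})$ is bounded by a polynomial in $d(x_{1},x_{2})$. Then the diffeomorphism is topologically conjugate to a hyperbolic affine automorphism of an infranilmanifold.

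\begin{prop}\label{prop:suspension}
If $\xi$ is constant then $f^{t}$ is orbit equivalent to a flow of type \textup{(I)}.
\end{prop}

\begin{proof}
We may assume that $\xi\equiv\infty$. Then all $g_{x}$ and all $\sigma(\gamma)$ are similarities. Denote their ratios by $e^{-b(x)}$ and $e^{-\chi(\gamma)}$. The function $b$ is continuous, and
\[
b(\gamma x)=b(x)+\chi(\gamma),\qquad b(f^{t}x)=b(x)+\tau(x,t).
\]
Let $\omega$ be a smooth closed $1$-form on $M$ in the class $\chi$. Its primitive on $\wt M$ is at bounded distance from $b$. So for large $T$ the closed form $\int_{0}^{T}(f^{t})^{*}\omega\,dt$ is positive on the generator of the flow. A nearby closed form with rational periods defines a fibration over the circle transverse to the flow. We obtain a connected global cross section $\Sigma$, whose return map $\varphi$ is Anosov.

A lift $\wt\Sigma\subset\wt M$ meets each orbit once. By Proposition \ref{prop:product} it is identified with $Y\times N$, with unstable leaves $\{y\}\times N$ and stable leaves $Y\times\{\zeta\}$. Under this identification $D$ is the projection to $N$.

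The group $\Gamma_{0}=\pi_{1}(\Sigma)$ acts on $N$ by isometries. Indeed, an element with ratio different from $1$ would fix a point $\zeta$ and so preserve $Y\times\{\zeta\}$, whereas the stable leaves of $\varphi$ are simply connected. Hence $b$ is bounded on $\wt\Sigma$. A lift $\wt\varphi$ is obtained by flowing to the next lift of $\Sigma$ and applying a fixed deck transformation. It therefore acts on $N$ by a similarity. Its ratio $\lambda$ exceeds $1$, because $b$ is bounded on $\wt\Sigma$ and tends to infinity along orbits.

Since $\Gamma_{0}$ acts cocompactly on $\wt\Sigma$ and isometrically on $N$, there is $C\geq1$ such that, for $x_{i}=(y_{i},\zeta_{i})$:
\begin{enumerate}
\item[(i)] if $d(x_{1},x_{2})\leq1$ then $d_{N}(\zeta_{1},\zeta_{2})\leq C$;
\item[(ii)] if $y_{1}=y_{2}$ and $d_{N}(\zeta_{1},\zeta_{2})\leq1$ then $d^{u}(x_{1},x_{2})\leq C$;
\item[(iii)] if $d(x_{1},x_{2})\leq1$ and $d_{N}(\zeta_{1},\zeta)\leq1$ then $d^{s}((y_{1},\zeta),(y_{2},\zeta))\leq C$.
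\end{enumerate}
Now let $x_{1},x_{2}$ be joined by a path $c$ of length $R$, and put $x_{12}=(y_{1},\zeta_{2})$. By (i), $D(c)$ has diameter at most $C(R+1)$. As $N$ is geodesic, (ii) gives $d^{u}(x_{1},x_{12})\ls R+1$.

Take the least $n\geq0$ with $\lambda^{n}\geq C(R+1)$, and let $L$ be a Lipschitz constant for $\varphi^{-1}$. The path $\wt\varphi^{-n}c$ has length at most $L^{n}R$, and its image under $D$ has diameter at most $1$. By (iii),
\[
d^{s}(x_{2},x_{12})\ls d^{s}(\wt\varphi^{-n}x_{2},\wt\varphi^{-n}x_{12})\leq C(L^{n}R+1).
\]
The right side is bounded by a polynomial in $R$, so Hammerlindl's theorem applies to $\varphi$.
\end{proof}

\section{Classification}\label{sec:classify}

Until the proofs of the main results we assume that $\xi$ is not constant, so we are in case (b). The group $\sigma(\Gamma)$ acts cocompactly on $X$ because $\pi$ is onto. Let
\[
F:\wt M=X\times Y\to T^{1}X
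\]
send $(p,y)$ to the unit vector at $p$ pointing away from $\xi(y)$. This map is equivariant, and $F^{-1}(v)$ is homeomorphic to $\xi^{-1}(v^{-})$, where $v^{-}$ is the backward endpoint of $v$. Let $\phi^{t}$ be the geodesic flow, and let $\psi^{t}$ be the continuous time change of $f^{t}$ satisfying $F\circ\psi^{t}=\phi^{t}\circ F$.

\begin{lem}\label{lem:alternative}
If $\sigma(\Gamma)$ is discrete then $\xi$ is onto. If it is not discrete, then every neighborhood of the identity in $G$ contains two elements of $\sigma(\Gamma)$ that freely generate a free group.
\end{lem}

\begin{proof}
If $\sigma(\Gamma)$ is discrete then it is a cocompact lattice and $F(\wt M)$ is closed. Intersecting with $T^{1}_{o}X$ shows that $\xi(Y)$ is closed. It equals $\p X$ because a cocompact lattice acts minimally on $\p X$.

Otherwise let $H$ be the closure of $\sigma(\Gamma)$ and $H^{0}\neq\{1\}$ its identity component. Suppose $H$ fixed a point $\zeta\in\p X$. Then $D^{-1}(\zeta)$ would project to a proper closed union of center-stable leaves in $M$, and so would be empty. This would mean $\xi\equiv\zeta$. Hence $H$ has no fixed point in $\p X$.

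The solvable radical of $H^{0}$ is normal in $H$, and it fixes a point of $X\cup\p X$. Suppose it is nontrivial. If it fixes a point of $X$, its fixed set is a proper $H$-invariant totally geodesic subspace, contrary to cocompactness. If not, it fixes exactly one or two points of $\p X$. Then $H$ fixes a point of $\p X$ or preserves a geodesic, which is again impossible. So $H^{0}$ is semisimple.

By Breuillard-Gelander \cite{BG03}, a dense subgroup of a connected semisimple Lie group contains a dense free subgroup. Apply this to $\sigma(\Gamma)\cap H^{0}$, and take two noncommuting elements of the free subgroup close to the identity.
\end{proof}

\begin{prop}\label{prop:circle}
If $s=1$ then $f^{t}$ is orbit equivalent to a flow of type \textup{(III)}.
\end{prop}

\begin{proof}
Here $Y\cong\R$. If $\gamma\neq1$ fixes a point of $Y$, then it translates a lift of a periodic orbit. By \eqref{line}, $\sigma(\gamma)$ then has translation length at least a fixed $\ell_{0}>0$. Choose a small symmetric neighborhood $U$ of the identity in $G$ such that elements of $U^{2}$ move $o$ by less than $\ell_{0}$. We also arrange that commutators of elements of $U$ lie in $U$, and that iterated commutators tend to the identity.

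Nontrivial elements of $\sigma^{-1}(U^{2})$ have no fixed points on $Y$. So the elements of $\sigma^{-1}(U)$ are increasing homeomorphisms of $Y$, and they are totally ordered by pointwise comparison. Put $|\gamma|=\max(\gamma,\gamma^{-1})$. For $\alpha,\beta\in\sigma^{-1}(U)$ we claim that
\begin{equation}\label{commutator}
|[\alpha,\beta]|\leq\max(|\alpha|,|\beta|).
\end{equation}
By symmetry assume $|\alpha|\leq|\beta|$. Both $\alpha$ and $\alpha'=\beta\alpha\beta^{-1}$ lie between $1$ and $|\beta|$, or both lie between $|\beta|^{-1}$ and $1$. In either case $[\alpha,\beta]=\alpha(\alpha')^{-1}$ lies between $|\beta|^{-1}$ and $|\beta|$, as claimed.

Suppose $\sigma(\Gamma)$ is not discrete. Take $\alpha_{0},\beta$ whose images lie in $U$ and freely generate a free group, and put $\alpha_{k+1}=[\alpha_{k},\beta]$. Then $\sigma(\alpha_{k})\neq1$ and $\sigma(\alpha_{k})\to1$, so the $\alpha_{k}$ take infinitely many values. But by \eqref{commutator} they move a given point of $X\times Y$ within a compact set. This contradicts the properness of the deck action.

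Hence $\Lambda=\sigma(\Gamma)$ is a cocompact lattice and $\xi$ is onto. The kernel $Z$ of $\sigma$ acts freely and properly on $Y$. It acts cocompactly, because it has finite index in the stabilizer of $\{o\}\times Y$ and this set has closed image in $M$. So $Y/Z$ is a circle. The action of $\Lambda$ and the map $\xi$ descend to it, and $M=\Lambda\backslash(X\times Y/Z)$. The orbits are described by Proposition \ref{prop:product}.
\end{proof}

For $s\geq2$ we will show that $\xi$ is a homeomorphism. The idea is to find one nonempty totally disconnected fiber of $\xi$, and then use the fact that $\R^{s}$ has one end. We begin by observing that $\psi^{t}$ contracts the fibers of $F$.

Fix a $\Gamma$-invariant family $\mathcal B$ of closed balls of a small radius $r<1$ that covers $\wt M$ and consists of finitely many free $\Gamma$-orbits. We take $r$ so small that two points of a ball with the same image under $D$ are at center-stable distance at most $1$.

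\begin{lem}\label{lem:contract}
Given $R,\e>0$, the following holds for all large $T$. Let $C$ be a subset of a fiber of $F$ that either lies in a ball of $\mathcal B$, or is connected and has diameter at most $R$. Then $\psi^{T}C$ has diameter less than $\e$.
\end{lem}

\begin{proof}
The map $D$ is constant on $C$. In both cases, any two points $z,z'\in C$ are joined by a chain of boundedly many balls of $\mathcal B$ in which consecutive balls share a point of $C$. So $d^{cs}(z,z')$ is bounded in terms of $R$. The orbit of $z'$ therefore contains a point $z''\in\W^{s}(z)$ at bounded stable distance from $z$.

Write $\psi^{T}z=f^{t}z$. As $T\to\infty$ we have $t\to\infty$ and $d(f^{t}z,f^{t}z'')\to0$, uniformly. Since $\pi$ is uniformly continuous, $\pi(f^{t}z'')$ is close to $\pi(\psi^{T}z)=\pi(\psi^{T}z')$. The points $f^{t}z''$ and $\psi^{T}z'$ lie on one orbit, so they differ by a short $\psi$-time. Hence $\psi^{T}z'$ is close to $\psi^{T}z$.
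\end{proof}

The geodesic flow preserves Liouville measure, while $\psi^{-t}$ stretches continua in fibers. These two facts are incompatible unless such continua are rare.

\begin{lem}\label{lem:light}
For Lebesgue almost every $\zeta\in\p X$, the set $\xi^{-1}(\zeta)$ is empty or totally disconnected.
\end{lem}

\begin{proof}
Call $z\in\wt M$ \emph{long} if it lies in a continuum $C\subset F^{-1}(F(z))$ with $\max_{w\in C}d(z,w)=1$. The set $\mathcal L$ of long points is closed and $\Gamma$-invariant. If a continuum in a fiber has diameter greater than $2$, then all its points are long, by the boundary bumping theorem. For $B\in\mathcal B$ put $E_{B}=F(B\cap\mathcal L)$. Writing $\operatorname{vol}$ for Liouville measure, set
\[
I=\sum_{B\in\Gamma\backslash\mathcal B}\operatorname{vol}(E_{B})<\infty.
\]
Fix $R>2$ and take $T$ from Lemma \ref{lem:contract} with $\e=1$. For $B,B'\in\mathcal B$ define the compact set
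\[
E_{B,B'}=E_{B}\cap\{F(\psi^{T}z):z\in B'\cap\mathcal L,\ d(\psi^{T}z,B)\leq1\}.
\]

Let $v\in E_{B}$, and let $C$ be a continuum witnessing this. By Lemma \ref{lem:contract} the continuum $\psi^{-T}C$ has diameter greater than $R$. So it consists of long points and meets at least $R/2$ balls $B'$. For each of these $v\in E_{B,B'}$. Thus
\[
\sum_{B'\in\mathcal B}\operatorname{vol}(E_{B,B'})\geq\frac R2\operatorname{vol}(E_{B}).
\]

Conversely, fix $B'$ and $v$. The set $\psi^{T}(B'\cap F^{-1}(\phi^{-T}v))$ has diameter less than $1$. So $v\in E_{B,B'}$ for at most $k$ balls $B$, where $k$ depends only on $\mathcal B$. Moreover $E_{B,B'}\subset\phi^{T}E_{B'}$. Thus
\[
\sum_{B\in\mathcal B}\operatorname{vol}(E_{B,B'})\leq k\operatorname{vol}(E_{B'}).
\]
Liouville measure is $G$-invariant, so we may sum both inequalities over the $\Gamma$-orbits of pairs $(B,B')$. This gives $RI/2\leq kI$. Since $R$ is arbitrary, $I=0$ and $F(\mathcal L)$ is null.

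If the locally compact set $F^{-1}(v)$ is not totally disconnected, then it contains a nondegenerate continuum. By Lemma \ref{lem:contract}, $\phi^{-n}v\in F(\mathcal L)$ for some integer $n$. So such $v$ lie in a null set, and the lemma follows from Fubini's theorem.
\end{proof}

It remains to exclude the possibility that almost every fiber is empty.

\begin{lem}\label{lem:positive}
The set $\xi(Y)$ has positive Lebesgue measure.
\end{lem}

\begin{proof}
Suppose it is null. By Lemma \ref{lem:alternative}, $\sigma(\Gamma)$ is not discrete. By Proposition \ref{prop:product}, $D^{-1}(\zeta)$ is a single center-stable leaf for every $\zeta\notin\xi(Y)$.

A partition of unity gives an equivariant, uniformly continuous map $\Theta$ from $\wt M$ to the probability vectors in $\ell^{1}(\Gamma)$. Put
\[
\Theta_{n}(x)=\frac1n\int_{0}^{n}\Theta(f^{t}x)\,dt.
\]
If $x$ and $x'$ lie on one center-stable leaf, then their forward orbits are asymptotic after a time shift. Hence $\|\Theta_{n}(x)-\Theta_{n}(x')\|_{1}\to0$.

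Fix an unstable leaf, and for $\zeta\notin\xi(Y)$ let $x_{\zeta}$ be its point with $D(x_{\zeta})=\zeta$. For $\gamma\in\Gamma$ the points $\gamma x_{\zeta}$ and $x_{\sigma(\gamma)\zeta}$ lie on one center-stable leaf. Let $\nu$ be a smooth positive probability measure on $\p X$ and put $p_{n}=\int\Theta_{n}(x_{\zeta})\,d\nu(\zeta)$. By dominated convergence,
\[
\limsup_{n\to\infty}\|\gamma p_{n}-p_{n}\|_{1}\leq\|\sigma(\gamma)_{*}\nu-\nu\|,
\]
where the right side is the total variation norm. It tends to $0$ as $\sigma(\gamma)$ tends to the identity.

So by Lemma \ref{lem:alternative}, for every $\e>0$ there are free generators $\alpha,\beta$ of a free subgroup of $\Gamma$ that move some probability vector on $\Gamma$ by less than $\e$. This subgroup acts freely on $\Gamma$. For $\e$ below an absolute constant, this contradicts the non-amenability of the free group of rank two.
\end{proof}

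\begin{prop}\label{prop:geodesic}
If $s\geq2$ then $f^{t}$ is orbit equivalent to a flow of type \textup{(II)}.
\end{prop}

\begin{proof}
Let $K=\xi^{-1}(\zeta)$ be any nonempty totally disconnected fiber. One exists by Lemmas \ref{lem:light} and \ref{lem:positive}. We claim that $Y$ is compact and that $K$ is a single point.

A closed totally disconnected set is nowhere dense in, and does not separate, a connected manifold of dimension at least two. So $Y\setminus K$ is homeomorphic to $\R^{s}$ by Proposition \ref{prop:product}. A point $y\in K$ has arbitrarily small relatively compact open neighborhoods $W$ with $\p W\cap K=\emptyset$. The compact set $\p W$ divides $Y\setminus K$ into $W\setminus K$ and $Y\setminus(\overline W\cup K)$. The first part accumulates at $y$, so it is unbounded in $\R^{s}$. Since $\R^{s}$ has one end, the second part is bounded. Therefore $Y$ is compact and $K\subset\overline W$. Shrinking $W$ proves the claim.

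As $Y$ is compact and $\Gamma$ acts cocompactly, the fibers of $F$ have uniformly bounded diameter. If $C$ is a component of a fiber, applying Lemma \ref{lem:contract} to $\psi^{-T}C$ for large $T$ shows that $C$ is a point. So every nonempty fiber of $\xi$ is totally disconnected, and the claim shows that $\xi$ is injective.

Compactness of $Y$ also implies that $\Gamma$ acts properly on $X$. Thus $\Lambda=\sigma(\Gamma)$ is a cocompact lattice, and $\xi$ is onto by Lemma \ref{lem:alternative}. Hence $\xi$ and $F$ are homeomorphisms. Since $\Gamma$ acts freely on $\wt M$, the group $\Lambda$ acts freely on $T^{1}X$. The map $F$ descends to the required orbit equivalence $M\to\Lambda\backslash T^{1}X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carnot}]
If $\xi$ is constant, apply Proposition \ref{prop:suspension}. Otherwise $N$ is the Iwasawa group of $X$, and we apply Proposition \ref{prop:circle} or \ref{prop:geodesic} according as $s=1$ or $s\geq2$.
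\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qi}]
By \cite[Theorem 1.1 and Proposition 2.21]{Bu25}, the universal cover of $\W^{cu}(x)$ is Gromov hyperbolic. Its boundary minus a distinguished point is $\W^{u}(x)$, on which $\rho$ is a visual metric. After composing the given quasi-isometry with an isometry of $X$, we may assume that it takes the distinguished point to $\infty$. Its boundary map is then quasisymmetric for the visual metrics based at these two points \cite[Chapter 5]{BS07}. On $\p X\setminus\{\infty\}$ such a metric is biLipschitz to a power of the Carnot-Carath\'eodory metric of the Iwasawa group $N$. Now $\dim N=\dim X-1\geq2$ and $N$ determines $X$, so Theorem \ref{thm:carnot} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qc}]
Scale the metric so that unstable balls of radius $10$ are uniformly biLipschitz to Euclidean balls. Let $q$ be a smooth biLipschitz coordinate chart on a ball in an unstable leaf, and let $B$ be a much smaller concentric ball. Take $y,z,z'\in B$ with $\rho(y,z)\leq\rho(y,z')=e^{-at}$. Then
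\[
d^{u}(f^{t}y,f^{t}z)\leq1=d^{u}(f^{t}y,f^{t}z').
\]
By hypothesis $q\circ f^{-t}$ is a uniformly quasiconformal embedding of the ball of radius $10$ about $f^{t}y$ into $\R^{u}$. Since $u\geq2$, it is uniformly quasisymmetric on the closed ball of radius $1$ \cite[Theorem 11.14]{He01}. Hence $|q(y)-q(z)|\ls|q(y)-q(z')|$, so $q$ is weakly quasisymmetric on $(B,\rho)$. This space is connected and doubling, so $q$ is quasisymmetric \cite[Theorem 10.19]{He01}. Theorem \ref{thm:carnot} applies with $N=\R^{u}$.
\end{proof}

\end{document}
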